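\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\fn{\mathfrak{n}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\mathrm{vol}}
\newcommand\Val{\mathrm{Val}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Tot{\mathrm{Tot}}
\newcommand\conv{\mathrm{conv}}
\newcommand\RG{\mathrm{R}\Gamma}

\newtheorem{lem}{\textsc{Lemma}}[section]
\newtheorem{prop}[lem]{\textsc{Proposition}}
\newtheorem{theo}[lem]{\textsc{Theorem}}
\numberwithin{equation}{section}

\begin{document}

\title{On contravariant tensor valuations on lattice polytopes and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We determine the translation invariant, $GL_n(\Z)$--contravariant valuations on lattice polytopes with values in symmetric tensors, for every dimension $n\ge 3$ and every rank $r\ge 1$. They are spanned by one sum over the facets and by a family of sums over the faces of codimension two, parametrised by the cusp forms of weight $r+2$ for $SL_2(\Z)$. For $n\ge 4$ the same holds with $SL_n(\Z)$ in place of $GL_n(\Z)$. That the list is complete is proved on the boundary of the Borel--Serre compactification.

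\section{Introduction}

Let $\Lambda=\Z^n$, $V=\Lambda\otimes\Q$ and $\Gamma=GL_n(\Z)$. A lattice polytope is the convex hull in $V_\R$ of a finite, non-empty subset of $\Lambda$. A map $Z$ from lattice polytopes to a vector space is a valuation if
$$
Z(P)+Z(Q)=Z(P\cup Q)+Z(P\cap Q)
$$
whenever all four sets are lattice polytopes. We consider valuations with values in $\Sym^rV_\R^*$, the space of polynomial functions of $y\in V_\R$ that are homogeneous of degree $r$. We denote by $\Val_r(n)$ the space of those which are translation invariant and contravariant:
\begin{equation}
Z(P+v)=Z(P),\qquad Z(\gamma P)(\gamma y)=Z(P)(y)\qquad(v\in\Lambda,\ \gamma\in\Gamma).
\end{equation}

For $r=0$, the theorem of Betke and Kneser \cite{BK} says that the coefficients of the Ehrhart polynomial form a basis. The problem of extending it to tensors has a covariant half, with values in $\Sym^rV_\R$, and the contravariant half just described. The first was treated by Ludwig and Silverstein \cite{LS} for $r\le 8$, and by Freyer, Ludwig and Rubey \cite{FLR} for all $r$ in the plane. As for the second, B\"or\"oczky and Ludwig \cite{BL} classified the contravariant valuations whose values are convex bodies, and their result contains the case $r=1$. For real polytopes and the group $SL_n(\R)$, classifications in all ranks are known; see Haberl and Parapatits \cite{HP} and Tang, Li and Leng \cite{TLL}. We know of no determination of $\Val_r(n)$ for $n\ge3$ and $r\ge 2$.

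The purpose of this paper is to give it for all $n\ge3$ and all $r\ge1$. One element is evident: the sum over the facets of $P$ of the lattice volume times the $r$-th power of the primitive normal. Other elements are obtained by summing, over the faces of codimension two, the lattice volume times a modular symbol attached to the normal cone. Our main result, Theorem~2.3, is that there is nothing else. Thus, $S_k$ being the space of cusp forms of weight $k$ for $SL_2(\Z)$,
\begin{equation}
\dim \Val_r(n)=1+\dim S_{r+2}\qquad (n\ge 3,\ r\ge 2).
\end{equation}
The first valuation of the second kind has rank $10$. It comes from Ramanujan's function $\Delta$, and exists in every dimension $n\geq 3$.

The construction is in \S~2. It combines McMullen's sums over faces \cite{Mc83} with Manin's relations between periods \cite{Ma}. Functions of plane cones that are additive under unimodular subdivision are familiar from the theory of Dedekind sums, cf.\ \cite{GP}.

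In \S~3 we show by dissections that a valuation missing from our list would give one that vanishes on polytopes of dimension $<n$, is homogeneous of degree one, and has rank $r>\binom n2$.

In \S~4 we bound the space of such valuations (Proposition~4.3). Dupont's description of scissors congruence by flag complexes \cite{Du} places them in a cohomology group built from the parabolic subgroups of $\Gamma$. Because $r$ is large, there is no square--integrable cohomology in the way, and everything comes from two maximal parabolic subgroups. This manner of computing from the boundary is Harder's \cite{Ha}; Goncharov \cite{Go} used it for $GL_3(\Z)$ and symmetric powers. We use it in the form of the weighted cohomology of Goresky, Harder and MacPherson \cite{GHM}.

Finally, \S~5 indicates what the argument leaves aside in dimensions $2$ and~$3$.

\section{Valuations from cusp forms: the construction}

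\subsection{} In this subsection and the next, $n\geq 2$. The volume of a lattice polytope of dimension $k$ is normalised by the lattice parallel to it, so that a unimodular $k$--simplex has volume $1/k!$. A valuation is \textbf{simple} if it vanishes on polytopes of dimension $<n$.

For $u\in V_\R^*$ let $P^u$ be the face of $P$ where $u$ is minimal. If $P\cup Q$ is convex, one has the standard identity of characteristic functions
\begin{equation}
1_{P^u}+1_{Q^u}=1_{(P\cup Q)^u}+1_{(P\cap Q)^u}.
\end{equation}
Therefore
$$
F_r(P)=\sum_{\nu}\vol_{n-1}(P^\nu)\,\nu^r ,
$$
where $\nu$ runs over the primitive vectors of $\Lambda^*$, belongs to $\Val_r(n)$. If $P$ has dimension $n-1$ and lies in $\ker \nu$, its value is $(1+(-1)^r)\,\vol(P)\,\nu^r$. So $F_r$ is simple exactly when $r$ is odd.

\subsection{} Let $\mathcal W_r$ be the space of real polynomials $\varphi(a,b)$, homogeneous of degree $r$, such that
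\begin{equation}
\varphi(a,b)=\varphi(b,a)=-\varphi(-a,b),\qquad
\varphi(a,b)=\varphi(a,a+b)+\varphi(a+b,b).
\end{equation}
These are the odd period polynomials. By the theorem of Eichler, Shimura and Manin (see \cite[\S 1.1]{KZ}),
$$
\dim \mathcal W_r=\dim S_{r+2},
$$
both sides being zero for $r$ odd. For instance, $\mathcal W_{10}$ is spanned by
$$
ab\,(a^2-b^2)^2(4a^2-b^2)(a^2-4b^2).
$$

Let $\sigma\subset V_\R^*$ be a rational convex cone of dimension $2$, possibly a half--plane or a plane. Subdivide it into cones, each spanned by a basis $(\nu_i,\nu_{i+1})$ of the lattice cut out by $\Lambda^*$ in the plane of $\sigma$, and put
$$
\varphi(\sigma)=\sum_i\varphi(\nu_i,\nu_{i+1})\in \Sym^rV_\R^* .
$$
Two such subdivisions have a common refinement, obtained from each by successive insertions of a ray $\nu_i+\nu_{i+1}$. By (2.2), $\varphi(\sigma)$ is therefore well defined and additive under subdivision. It vanishes on half--planes, since $\varphi(\nu,\mu)+\varphi(\mu,-\nu)=0$, and hence on planes.

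For a face $G$ of $P$ let $N_G=\{u: G\subset P^u\}$. We define
\begin{equation}
C_\varphi(P)=\sum_{\dim G=n-2}\vol(G)\,\varphi(N_G).
\end{equation}

\begin{lem}
$C_\varphi$ is a simple valuation, and belongs to $\Val_r(n)$.
\end{lem}

Fix a rational plane $H\subset V_\R^*$. For $u\in H$ outside finitely many rational lines, $P^u$ lies in a translate of $H^\perp$. The step function $u\mapsto\vol_{n-2}(P^u)$ on $H$ is then $\sum\vol(G)1_{N_G}$, the sum being over the faces $G$ of dimension $n-2$ parallel to $H^\perp$. By (2.1) it is a valuation of $P$. Since $\varphi$ is additive, it defines a linear map on such step functions; applying it and summing over $H$ we get (2.3). The relations (1.1) are clear. If $\dim P<n$, each $N_G$ in (2.3) is a half--plane or a plane, so $C_\varphi(P)=0$.

\subsection{} Let $T_n=\{0\le x_1\le\dots\le x_n\le1\}$. The primitive inner normals of its facets are
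\begin{equation}
y_i=x_i-x_{i-1}\quad(1\le i\le n+1),\qquad x_0=x_{n+1}=0 .
\end{equation}
Their sum is zero, and any $n$ of them form a basis of $\Lambda^*$. Thus
\begin{equation}
F_r(T_n)=\frac1{(n-1)!}\sum_i y_i^r,\qquad
C_\varphi(T_n)=\frac1{(n-2)!}\sum_{i<k}\varphi(y_i,y_k).
\end{equation}
In particular $F_r\neq0$ for $r\ge2$, while $F_1=0$ is Minkowski's relation.

\begin{lem}
For $n\ge3$ the map $\varphi\mapsto C_\varphi$ is injective.
\end{lem}

Assume $C_\varphi(T_n)=0$. Take $(y_1,\dots,y_4)=(t+e,-t,c,d)$ with $c+d+e=0$, and the other $y_i$ zero. By (2.2), $\varphi(t+e,-t)=\varphi(t+e,e)-\varphi(t,e)$. Hence
$$
\psi(t+e)-\psi(t)+\varphi(c,d)=0,\qquad \psi(t)=\varphi(t,c)+\varphi(t,d)+\varphi(t,e),
$$
and $\psi$ has degree $\le1$ in $t$. Write $\varphi=\sum\alpha_m a^{r-m}b^m$, with $m$ odd. As $c^m+d^m+e^m$ is not identically zero for $m\ge3$, we get $\alpha_m=0$ for $3\le m\le r-3$. So $\varphi$ is a multiple of $a^{r-1}b+ab^{r-1}$. But (2.2) with $b=0$ gives $\varphi(a,a)=0$, whence $\varphi=0$.

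We can now state the result.

\begin{theo}
Let $n\ge3$ and $r\ge1$.

$(i)$ One has
$$
\Val_r(n)=\R F_r\oplus\{C_\varphi:\varphi\in\mathcal W_r\}.
$$
Its dimension is $0$ for $r=1$, and $1+\dim S_{r+2}$ for $r\ge2$.

$(ii)$ If $n\ge4$, a valuation with values in $\Sym^rV_\R^*$ that satisfies $(1.1)$ for $\gamma\in SL_n(\Z)$ belongs to $\Val_r(n)$.
\end{theo}

The sum is direct because $F_r$ is not simple when $\mathcal W_r\ne0$. The rest of the proof occupies \S~3 and \S~4.

\section{Reduction to degree one: dissections}

\subsection{} Let $\eps$ be one of the characters $1$, $\det$ of $\Gamma$. We say that a valuation has \textbf{type} $\eps$ if it is translation invariant and
$$
Z(\gamma P)(\gamma y)=\eps(\gamma)Z(P)(y)\qquad(\gamma\in\Gamma).
$$
A valuation as in Theorem~2.3\,$(ii)$ is a sum of valuations of the two types. So $(ii)$ asserts that there is no non--zero valuation of type $\det$.

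We use the following theorem of McMullen \cite{Mc77,Mc09}. A translation invariant valuation on lattice polytopes is a sum $Z=\sum_{j=0}^nZ_j$ of translation invariant valuations such that $Z_j(kP)=k^jZ_j(P)$ for all integers $k\ge1$. We say that $Z$ has \textbf{degree one} if $Z=Z_1$.

For a rational polytope $P$, choose $k$ such that $kP$ is a lattice polytope, and set $Z(P)=\sum k^{-j}Z_j(kP)$. This extends $Z$ to a valuation on rational polytopes, invariant under $V$, of the same type, and simple if $Z$ is. In the simple case, cutting by all the hyperplanes involved, we see that $\sum m_iZ(P_i)=0$ whenever $\sum m_i1_{P_i}=0$ almost everywhere.

By a \textbf{cocycle} on $V$ we mean a translation invariant function $c$ on $V^{n+1}$, zero on affinely dependent tuples, such that
$$
\sum_{i=0}^{n+1}(-1)^ic(v_0,\dots,\widehat{v_i},\dots,v_{n+1})=0 .
$$
By what we just saw, a simple valuation $Z$ gives the cocycle
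\begin{equation}
c_Z(v_0,\dots,v_n)=\mathrm{sgn}\det(v_1-v_0,\dots,v_n-v_0)\cdot Z(\conv(v_0,\dots,v_n)),
\end{equation}
which determines $Z$. If $Z$ has type $\eps$, then $c_Z$ is $\Gamma$--equivariant with values in
$$
E=\Sym^rV_\R^*\otimes\chi,\qquad \chi=\eps\cdot\det .
$$

The next lemma is essentially that of Betke and Kneser.

\begin{lem}
Let $n\ge1$.

$(i)$ A cocycle that vanishes on unimodular simplices vanishes on $\Lambda^{n+1}$.

$(ii)$ Let $c$ be a real--valued cocycle with $c\circ\gamma=\chi(\gamma)c$ for $\gamma\in\Gamma$. On $\Lambda^{n+1}$, it is zero if $\chi=1$, and a multiple of $\det(v_1-v_0,\dots,v_n-v_0)$ if $\chi=\det$.
\end{lem}

If a non--degenerate lattice simplex is not unimodular, some $v\in\Lambda$ has barycentric coordinates $t_i$ that are not all integers. Their fractional parts add up to an integer $k\ge1$, and more than $k$ of them are non--zero. Subtract $1$ from $k-1$ of the non--zero fractional parts. We obtain a new $v\in\Lambda$ with all $|t_i|<1$. Replacing $v_i$ by $v$ multiplies the determinant by $t_i$, so $(i)$ follows from the cocycle relation by induction.

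In $(ii)$, $c$ is determined on unimodular simplices by a single value. This settles $\chi=\det$, the determinant being a cocycle. If $\chi=1$, the relation for $(v_0,v_1,v_0,v_2,\dots,v_n)$ shows that this value is its own opposite.

Consequently a simple, real--valued valuation is a multiple of the volume if it has type $1$, and is zero if it has type $\det$. From now on $r\ge1$.

\begin{lem}
Let $n\ge2$, and let $Z$ have type $\eps$. If $\eps=\det$, or if $r$ is odd, $Z$ is simple. Otherwise $Z-\alpha F_r$ is simple for some $\alpha\in\R$.
\end{lem}

Write $\Lambda=\Lambda_1\oplus\Lambda_2$ and let $P$ have its vertices in $\Lambda_1$. The polynomial $Z(P)$ is invariant under the shears in $\Hom(\Lambda_2,\Lambda_1)$ and under $SL(\Lambda_2)$. If $\Lambda_2$ has rank $2$ it is therefore constant, hence zero. If $\Lambda_1=\ker\nu$, with $\nu$ primitive, we get $Z(P)=\mu(P)\nu^r$, where $\mu$ is a simple real--valued valuation of type $\eps$ on $\Lambda_1$. So $\mu=0$ if $\eps=\det$, and $\mu=2\alpha\,\vol$ if $\eps=1$. In the latter case the reflection in $\Lambda_1$ shows that $\alpha=0$ for $r$ odd. Since $\Gamma$ is transitive on the $\nu$, the lemma follows.

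\subsection{} Let $Z$ be simple, of type $\eps$, with $n\ge2$. For a lattice polytope $Q$ in $\R^{n-1}$ put
$$
(\pi Z)(Q)(y')=Z(Q\times[0,1])(y',0).
$$
This is a simple valuation of type $\eps$ in dimension $n-1$. The definitions give, for $n\ge3$,
\begin{equation}
\pi F_r=F_r\quad(r\text{ odd}),\qquad \pi C_\varphi=C_\varphi .
\end{equation}

\begin{lem}
$(i)$ $Z(Q\times[0,1])(y',t)$ does not depend on $t$.

$(ii)$ If $\pi Z=0$, then $Z$ has degree one.
\end{lem}

Let $\Lambda=\Lambda_1\oplus\Lambda_2$, with $\Lambda_1$ of rank $p$, $1\le p<n$. Let $T=\conv(v_0,\dots,v_p)$ be a unimodular simplex of $\Lambda_1$, and $B$ a lattice polytope of $\Lambda_2$. Put $v=v_1-v_0$, and let $T^+$, $T^-$ be the facets of $T$ opposite to $v_0$, $v_1$. For $s\in\Lambda_2^*$ let $\gamma$ be the shear that fixes $\Lambda_1$ and sends $b\in\Lambda_2$ to $b+s(b)v$. Translating $B$, we may assume $s\ge0$ on $B$. Put
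$$
B'=\{b+tv: b\in B,\ 0\le t\le s(b)\}.
$$
Looking at each line parallel to $v$, we find that almost everywhere
\begin{equation}
1_{T+B}+1_{T^++B'}=1_{\gamma(T+B)}+1_{T^-+B'} .
\end{equation}

If $p=1$, the polytopes $T^\pm+B'$ are translates of each other. So $Z(T+B)$ is invariant under all the $\gamma$, which is $(i)$.

Now assume $\pi Z=0$. We show that $Z(T+B)=0$ for all these data, by induction on $p$. For $p=1$ this follows from $(i)$. For $p\ge2$, the $T^\pm+B'$ are products of the same kind, with $p-1$ in place of $p$ and $\Z v\oplus\Lambda_2$ in place of $\Lambda_2$. So $Z(T+B)$ is again invariant under the $\gamma$. As the edges of $T$ span $\Lambda_1$, this polynomial depends only on the component $y''\in\Lambda_2\otimes\R$. But $A\mapsto Z(A+B)(0,y'')$ is a simple real--valued valuation of type $\eps$ on $\Lambda_1$, and it vanishes on the unit cube by the case $p=1$. It is therefore zero.

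The hyperplanes $x_i\in\Z$ cut $kT_n$ into $k$ translates of $T_n$ and products $T+B$. Hence $P\mapsto Z(kP)-kZ(P)$ vanishes on unimodular simplices, and $(ii)$ follows from Lemma~3.1.

\subsection{} In this subsection $n\ge3$. If $n\ge4$ we assume that Theorem~2.3\,$(i)$ is known in dimension $n-1$.

\begin{lem}
Let $Z$ be simple, of type $\eps$. If $\eps=\det$, then $\pi Z=0$. If $\eps=1$, then $\pi Z=0$ after subtracting a multiple of $F_r$ $(r$ odd$)$ or some $C_\varphi$ $(r$ even$)$.
\end{lem}

For $\eps=\det$, apply the reflection $t\mapsto-t$ and Lemma~3.3\,$(i)$. For $\eps=1$ and $n\ge4$, use the assumption and (3.2).

Let $\eps=1$ and $n=3$. If $r$ is even, $2(\pi Z)(T_2)$ is the value of $\pi Z$ on the unit square. By Lemma~3.3\,$(i)$ in dimension $2$, it depends on neither coordinate. So $\pi Z=0$.

If $r$ is odd, write $Z(T_3)=f(y_1,\dots,y_4)$ and $(\pi Z)(T_2)=g(y_1,y_2,y_3)$. These are symmetric polynomials on the hyperplanes $\sum y_i=0$. We cut $2T_3$ in two ways. It consists of four translates of $T_3$ and a centrally symmetric octahedron, on which $Z$ vanishes since $r$ is odd. It also consists of two translates of $T_3$ and translates of $T_2\times T_1$ and $T_1\times T_2$. Hence
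$$
2f(y_1,\dots,y_4)=g(y_1,y_2,y_3+y_4)+g(y_1+y_2,y_3,y_4).
$$
With $G(a,b)=g(a,b,-a-b)$, this shows that $G(a,b)+G(a+b,c)$ is symmetric in $a,b,c$. By Lazard's lemma \cite{La}, a homogeneous symmetric polynomial with this property is a multiple of $(a+b)^r-a^r-b^r$. So $\pi Z$ is a multiple of $F_r$, and we conclude by (3.2).

\begin{prop}
Let $Z\ne0$ be simple, of type $\eps$, with $\pi Z=0$. Then $Z$ has degree one and $r>\binom n2$.
\end{prop}

The first assertion is Lemma~3.3. Write $Z(T_n)=f(y_1,\dots,y_{n+1})$; then $f\ne0$ by Lemma~3.1. If $\eps=\det$, $f$ is alternating, so $r\ge\binom{n+1}2$.

Let $\eps=1$, so that $f$ is symmetric. We take the coordinates (2.4) for $T_{n-1}$, and cut $T_{n-1}\times[0,1]$ according to the position of $t$ among the $x_i$. For any simple valuation of type $1$ this gives
\begin{equation}
(\pi Z)(T_{n-1})=\sum_{i=1}^nf(y_1,\dots,y_{i-1},\,t-x_{i-1},\,x_i-t,\,y_{i+1},\dots,y_n).
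\end{equation}
In our case the sum is zero. Put $t=0$ and exchange $y_1$ and $y_2$. Only the term $i=2$ changes, so
$$
f(y_1,-y_1,y_1+y_2,y_3,\dots,y_n)=f(y_2,-y_2,y_1+y_2,y_3,\dots,y_n).
$$
Fix $y_3,\dots,y_n$ with $z=y_1+y_2\ne0$. The even polynomial $h(q)=f(q,-q,z,y_3,\dots,y_n)$ satisfies $h(q)=h(z-q)$. It is periodic, hence constant:
\begin{equation}
f(q,-q,z_1,\dots,z_{n-1})=f(0,0,z_1,\dots,z_{n-1})=:f''(z_1,\dots,z_{n-1}).
\end{equation}

We claim that $f''=0$. If $n=3$, (3.5) gives $f''(q,-q)=f(0,0,0,0)=0$. Let $n\ge4$. Then
$$
Z'(Q)(y')=Z\bigl(\conv(Q\times\{0\},\,e_n)\bigr)(y',0)
$$
is a simple valuation of type $1$ in dimension $n-1$. Indeed a translation of $Q$ changes the pyramid by a translation and by a shear fixing $\R^{n-1}$. Its value on $T_{n-1}$ is $f(y_1,\dots,y_n,0)$. By our assumption $Z'$ is a multiple of $F_r$, or some $C_\varphi$; put $d=1$ or $d=2$ accordingly. By (2.5) and (3.2),
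$$
(\pi Z')(T_{n-2})=(n-1-d)f''.
$$
Now put $y_n=0$ in (3.4). The terms $i<n$ add up to $(\pi Z')(T_{n-2})$, by (3.4) for $Z'$. The last term is $f''$, by (3.5). Thus $(n-d)f''=0$, which proves the claim.

So $f$ is divisible by all the forms $y_i+y_k$, $i<k$. For $n\ge4$ they are pairwise non--proportional on $\sum y_i=0$, and $r\ge\binom{n+1}2$. For $n=3$ we get $r\ge3$. If $r=3$, $f$ is a multiple of $\sum y_i^3$ and $Z$ a multiple of $F_3$, which is excluded by (3.2).

\section{Relation with the cohomology of the boundary}

\subsection{} We first recall Dupont's argument \cite{Du}, in the form that we need. Here $n\ge1$. Let $K_\bullet$ be the complex
$$
K_{s-1}=\bigoplus_{0\neq V_1\subsetneq\dots\subsetneq V_s=V}V_1\qquad(1\le s\le n),
$$
whose differential is the alternating sum of the omissions of $V_1,\dots,V_{s-1}$. We call a cocycle \textbf{homogeneous} if it is multiplied by $k$ under the dilation by any integer $k\ge1$.

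\begin{lem}
The homology of $K_\bullet$ is concentrated in degree $n-1$, and the linear maps on $H_{n-1}(K_\bullet)$ are the homogeneous cocycles.
\end{lem}

For a subspace $U$, let $B_\bullet(U)$ be the normalised bar complex of the additive group $U$, with rational coefficients, in degrees $q\geq1$. It has a basis of $(q+1)$--tuples in $U$ modulo translation, and $H_q(B_\bullet(U))=\bigwedge^qU$. Form the double complex with $B_\bullet(V_1)$ in place of $V_1$.

If the differences of a tuple span $U\ne V$, the flags with $V_1\supset U$ form an acyclic complex. So the total complex is quasi--isomorphic to the quotient $\bar B_\bullet$ of $B_\bullet(V)$ by the tuples that do not span $V$ affinely. This is zero in degrees $<n$, and the linear maps on $H_n(\bar B_\bullet)$ are the cocycles.

In the other spectral sequence, the dilation by $k$ acts on the row of $\bigwedge^q$ by $k^q$. So it degenerates, and $H_m(K_\bullet)$ is the direct summand of $H_{m+1}(\bar B_\bullet)$ where the dilation acts by $k$. This proves the lemma.

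For a $\Gamma$--module $F$ over $\R$ put $C_n(F)=\mathrm{RHom}_\Gamma(K_\bullet,F)$. By the lemma,
\begin{equation}
H^iC_n(F)=0\qquad(i<n-1),
\end{equation}
and $H^{n-1}C_n(F)$ is the space of equivariant homogeneous cocycles with values in $F$. In particular, (3.1) embeds the simple valuations of type $\eps$ and degree one in $H^{n-1}C_n(E)$. Moreover, by Lemma~3.1\,$(ii)$,
\begin{equation}
\dim H^{m-1}C_m(\chi)=\begin{cases}1&\text{if $m=1$ and $\chi=\det$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

From now on $P$ denotes a standard parabolic subgroup of $GL_n$, possibly $GL_n$ itself. It is the stabiliser of a flag $V_1\subsetneq\dots\subsetneq V_s=V$. We call the integers $\dim V_i$ ($i<s$) the \textbf{cuts} of $P$, and put $\Gamma_P=\Gamma\cap P$. Since $\Gamma$ is transitive on the flags with given cuts, Shapiro's lemma gives
\begin{equation}
C_n(F)=\Tot_P\ \RG(\Gamma_P,V_1^*\otimes F)[1-s].
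\end{equation}
This is the total complex of the cube of restriction maps. The same complex without the factor $V_1^*$ is obtained from the Tits building. By the theorem of Solomon and Tits, it too has no cohomology in degrees $<n-1$.

\subsection{} The terms of (4.3) are the cohomology of the faces of the Borel--Serre compactification \cite{BS}. We recall their structure. As usual, one works with a neat normal subgroup of finite index and takes invariants. The character $\chi$ is carried along as a character of finite order, and does not enter the weights.

Let $F$ be the irreducible representation of $GL(V^*)$ with highest weight $\lambda$. Its \textbf{entries} are the integers $\lambda_i+n-i$. Let $N$ be the unipotent radical of $P$. The cohomology of $\Gamma\cap N$ with coefficients in $F$ is $H^\bullet(\fn,F)$. By Kostant's theorem \cite{Ko}, it has one irreducible summand for each distribution $w$ of the entries into blocks $X_1,\dots,X_s$ with $|X_i|=\dim V_i/V_{i-1}$. This summand lies in degree
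$$
\ell(w)=\#\{(x,x'):\ x\in X_i,\ x'\in X_k,\ i<k,\ x>x'\}.
$$
If $X_i=\{\xi_1>\xi_2>\cdots\}$, its factor for $GL((V_i/V_{i-1})^*)$ has highest weight
\begin{equation}
\mu_j=\xi_j-\dim V_i+j .
\end{equation}
So the entries of this factor are, up to a shift, the elements of $X_i$. When $s=2$ we write the summand as $F'_w\otimes F''_w$.

We call a summand \textbf{positive} at a cut if the mean of the entries placed after the cut exceeds the mean of those placed before, and \textbf{negative} if it is smaller. This compares with the middle weight $-\rho$ the character by which the centre of the corresponding maximal Levi subgroup acts.

In \cite{GHM} the cohomology of the faces is computed by sheaves of special differential forms on the reductive Borel--Serre compactification. The stalk cohomology along the stratum of $P$ is $H^\bullet(\fn,F)$. Positivity at a cut defines a subcomplex of these forms, compatible with the restriction to smaller faces. This truncation by weights is exact, and applies to any algebraic representation of $P$. All our filtrations are taken in these complexes.

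The forms that are positive at all cuts give the middle weighted cohomology. We use the following known facts. If no summand has equal means at any cut, this is the $L^2$--cohomology (Zucker \cite{Zu}, Nair \cite{Na}). Being of finite dimension, it is then given by the discrete spectrum \cite{BG}. Hence it vanishes unless the restriction of $F$ to $SL_n$ is self--dual \cite[II.6.12]{BW}.

Assume henceforth that $n\ge3$ and $r>\binom n2$. The entries of $E$ are
\begin{equation}
r+n-1,\quad n-2,\quad n-3,\ \dots,\ 0 .
\end{equation}
We call the first one the \textbf{top} entry. Tensoring a summand with some $(V_i/V_{i-1})^*$ raises one of the entries by $1$, and so does tensoring $E$ with $V^*$. Even after this, a family of entries without the top has mean $\le n-1$. A family $X$ containing the top has mean $>n-1$, since
$$
\sum_{x\in X}\bigl(x-(n-1)\bigr)\ \ge\ r-\binom n2\ >\ 0 .
$$
\textit{Thus a summand is positive at a cut if the top entry is placed after the cut, and negative otherwise.}

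Let now $F$ be an irreducible representation of $GL_a$, twisted by $\chi$, whose entries form, up to a shift, such a family $X$. Denote by a superscript $-$ the quotient that is negative at all cuts; it retains the summands with the top in the first block. Put
$$
W_a(F)=\Tot_{P\subset GL_a}\ \RG(\Gamma_P,F)^-[1-s].
$$

\begin{lem}
$(i)$ $W_a(F)$ is acyclic for $a\ge3$. For $a=2$ and $X=\{\xi_1>\xi_2\}$, its cohomology lies in degree $1$ and has the dimension of $S_{\xi_1-\xi_2+1}$. For $a=1$ it lies in degree $0$.

$(ii)$ $\RG(GL_a(\Z),F)$ has a finite filtration with quotients
$$
W_k(F'_w)\otimes\RG(GL_{a-k}(\Z),F''_w)[-\ell(w)],\qquad 1\le k\le a,
$$
where $w$ runs over the distributions into two blocks such that the first has $k$ elements and contains the top. In particular $H^i(GL_a(\Z),F)=0$ for $i<a-1$.
\end{lem}

The complex $W_a(F)$ is the complex of sections of a complex of sheaves. Consider its stalk along the stratum of $Q$, and a summand of $H^\bullet(\fn_Q,F)$ whose set of negative cuts is $J$. This summand occurs once for each $P$ whose cuts lie in $J$. It contributes the complex of subsets of $J$, which is acyclic unless $J=\emptyset$. So $W_a(F)$ computes the weighted cohomology, which is the $L^2$--cohomology.

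Self--duality means that $X$ is symmetric about its mean. For $a\ge3$ this is impossible, since the top is the only entry above the mean and none equals it. For $a=2$ the assertion is the Eichler--Shimura isomorphism for $GL_2(\Z)$. This proves $(i)$.

For $(ii)$, filter the sheaf of all special forms by the subsheaves $\mathcal G^k$ of forms positive at all cuts $<k$. Then $\mathcal G^1$ is everything and $\mathcal G^a$ is the weighted sheaf. For $k<a$, the quotient $\mathcal G^k/\mathcal G^{k+1}$ is supported on the closed stratum with the single cut $k$. It is negative at $k$, positive at the earlier cuts, and unrestricted at the later ones. Kostant's theorem and the K\"unneth formula give the stated quotients. Only $k\le2$ contributes. If $k=1$, then $\ell(w)=a-1$. If $k=2$, then $\ell(w)\ge a-2$ and $W_2$ lies in degree~$1$.

\subsection{} We now compute $H^{n-1}C_n(E)$. In (4.3), let $C'$ be the subcomplex where the top is not in the first block, and let $C''$ be the quotient.

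We filter $C'$ by the last cut $m$ that precedes the top. In the graded piece, the cuts before $m$ are arbitrary and those after $m$ are negative. Applying Kostant's theorem at the cut $m$, we find that $C'$ is a successive extension of the complexes
$$
C_m(E'_w)\otimes W_{n-m}(E''_w)[-\ell(w)-1],\qquad 1\le m<n,
$$
with the top in the second block. By Lemma~4.2, only $m=n-1$ and $m=n-2$ contribute. In both cases, by (4.1), the cohomology lies in degrees $\ge n-1+\ell(w)$.

In degree $n-1$ we must therefore have $\ell(w)=0$. Then $E'_w=\chi$, and for $m=n-2$ the second block is $\{r+n-1,n-2\}$, which gives the weight $r+2$. By (4.2) we obtain
\begin{equation}
\dim H^{n-1}C'\le\begin{cases}\dim S_{r+2}&\text{if $n=3$ and $\chi=\det$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

To treat $C''$ we use the exact sequences
$$
0\longrightarrow (V/V_1)^*\longrightarrow V^*\longrightarrow V_1^*\longrightarrow0,
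$$
which are compatible with refinement of the flag. The middle term gives $W_n(V^*\otimes E)$, which is acyclic since $n\ge3$. Hence $H^{n-1}C''=H^nD$, where
$$
D=\Tot_{P\neq GL_n}\ \RG(\Gamma_P,(V/V_1)^*\otimes E)^-[1-s].
$$
Filter $D$ by $a=\dim V_1$, and put $b=n-a\geq1$. It is a successive extension of the complexes
\begin{equation}
\RG(GL_a(\Z),E'_w)\otimes D_w[-\ell(w)-1],
\end{equation}
with the top in the first block. Here $D_w$ is the total complex over all standard parabolic subgroups of $GL_b$, without truncation, with coefficients in $(V/V_1)^*\otimes E''_w$.

The first factor of (4.7) starts in degree $a-1$, by Lemma~4.2. The second starts in degree $b-1$, by the theorem of Solomon and Tits. Finally $\ell(w)\ge b$, because of the top entry. So the cohomology of (4.7) lies in degrees
$$
\ge (a-1)+(b-1)+b+1=n+b-1 .
$$
A contribution to degree $n$ requires $b=1$ and $\ell(w)=1$, so that the second block is $\{n-2\}$. By (4.4), $(V/V_1)^*\otimes E''_w=\chi$ and $E'_w=\Sym^{r+1}V_1^*\otimes\chi$. Thus $H^{n-1}C''$ is a subquotient of
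\begin{equation}
H^{n-2}\bigl(GL_{n-1}(\Z),\Sym^{r+1}V_1^*\otimes\chi\bigr)\otimes H^0(GL_1(\Z),\chi).
\end{equation}

If $\chi=\det$, the second factor is zero. Suppose $\chi=1$ and $n\ge4$. We apply Lemma~4.2\,$(ii)$ to the first factor, with $a=n-1\ge3$. In degree $a-1$ there are two possible contributions. The first block is either the top alone, or the top together with the entry $0$. In both cases the cohomology of $GL_{a-k}(\Z)$ is taken in degree $0$. In both cases (4.4) shows that its coefficients are $\det^{-1}$, and $a-k\ge1$. So (4.8) is zero again. Together with (4.6), this gives:

\begin{prop}
Let $n\ge3$ and $r>\binom n2$. The space of simple valuations of type $\eps$ and degree one, with values in $\Sym^rV_\R^*$, is zero if $n\ge4$. It has dimension at most $\dim S_{r+2}$ if $n=3$ and $\eps=1$.
\end{prop}

\subsection{} We can now finish the proof of Theorem~2.3, by induction on $n$. Let $\mathcal N$ be the space of simple valuations of type $\eps$ such that $\pi Z=0$. By Lemmas~3.2 and~3.4, any valuation of type $\det$ lies in $\mathcal N$, and so does any valuation of type $1$ after subtracting some $\alpha F_r+C_\varphi$. By Proposition~3.5, either $\mathcal N=0$ or Proposition~4.3 applies to it.

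Let $n=3$ and $\eps=1$. Then $\dim\mathcal N\le\dim S_{r+2}$. On the other hand $C_\varphi$ is zero in dimension $2$, since the normal cones of the vertices of a polygon fill the plane. By (3.2), the valuations $C_\varphi$ in dimension $3$ lie in $\mathcal N$. By Lemma~2.2 they exhaust it, and $(i)$ follows.

For $n\ge4$ we have $\mathcal N=0$ for both types. This gives $(i)$ and $(ii)$.

\section{Small dimensions}

\subsection{} The hypothesis $n\ge3$ is used in an essential way. For $n=2$ the valuations $C_\varphi$ vanish, as we just saw. Moreover the complex $W_n(V^*\otimes E)$, which we discarded in \S~4.3, need no longer be acyclic: it carries the cusp forms of weights $r+1$ and $r+3$. In the plane, contravariant and covariant tensors differ only by a power of the determinant, and we refer to \cite{FLR} for the covariant theory.

\subsection{} We have not proved Theorem~2.3\,$(ii)$ for $n=3$. In that case, with $\chi=1$, the space (4.8) is $H^1(GL_2(\Z),\Sym^{r+1}V_1^*)$, which has the dimension of $S_{r+3}$ by Lemma~4.2. Our argument thus shows only that the valuations of type $\det$ on $\Z^3$ form a space of dimension at most $\dim S_{r+3}$. In particular $(ii)$ holds for $n=3$ when $r$ is even. For $r$ odd, one would have to compute the connecting map $H^2C''\rightarrow H^3C'$, which our estimates on degrees do not determine.

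\end{document}
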